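\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\CP}{{\bf CP}}
\newcommand{\id}{{\rm id}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cK}{{\cal K}}
\newcommand{\sH}{{\sf H}}
\newcommand{\sV}{{\sf V}}
\newcommand{\sR}{{\sf R}}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\sect}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\newcommand{\subs}[1]{\medskip\noindent{\it #1}\par\nopagebreak\medskip}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1} {\sl #2}\par\medskip}
\newcommand{\bib}[1]{\smallskip\noindent[#1]\ }

\begin{document}

\title{Strictly ergodic loops with prescribed\\ rotation number and homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
A smooth loop $h$ of diffeomorphisms of a closed manifold $Y$ and an irrational number $\alpha$ define a skew product $(t,p)\mapsto(t+\alpha,h(t)p)$ of $S^1\times Y$. We prove that on every closed connected symplectic manifold, and for \emph{every} irrational $\alpha$, some contractible Hamiltonian loop makes this map strictly ergodic. The Anosov--Katok method gives such loops only for Liouville numbers. We also prove that in dimension at least four every homotopy class of volume-preserving loops with zero flux contains a strictly ergodic loop, and that any Diophantine $\alpha$ will do. Thus Polterovich's obstruction in terms of Hofer's norm has no volume-preserving counterpart. Both theorems come from a version of the conjugation method in which the conjugacy built at one stage amplifies the perturbations made at the next.

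\sect{1. Introduction and results}

\subs{1.1 Two problems on strictly ergodic loops}

Throughout, $Y$ is a closed connected manifold of positive dimension, $S^1=\R/\Z$, and smooth means $C^\infty$. For a smooth loop $h$ of diffeomorphisms preserving a volume form $\mu$ of total mass one, put
$$T_{h,\alpha}(t,p)=(t+\alpha,h(t)p).$$
This map is \emph{strictly ergodic} exactly when $dt\times\mu$ is its only invariant probability measure. In that case every orbit, without exception, is equidistributed.

Polterovich [P] studied these maps for loops in the group $\Ham(Y)$ of Hamiltonian diffeomorphisms of a symplectic manifold. He constructed contractible loops which are strictly ergodic for suitable $\alpha$. He also showed that the homotopy class of a strictly ergodic loop has zero asymptotic Hofer norm. On the monotone one-point blow-up of $\CP^2$ this excludes every non-trivial element of $\pi_1(\Ham)=\Z$.

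We take up two matters left open there. The first concerns the number $\alpha$: the construction works only when $\alpha$ is extremely well approximated by rationals [P, 1.7.B]. The second concerns the obstruction. On the evidence of examples on tori, Polterovich suggested that it is special to the Hamiltonian category and disappears for volume-preserving loops [P, 1.7.C].

\subs{1.2 Arbitrary rotation numbers}

\stat{Theorem 1.2.A.}{Let $Y$ be a closed connected symplectic manifold and let $\alpha$ be any irrational number. There is a smooth contractible loop $h:S^1\to\Ham(Y)$ such that $T_{h,\alpha}$ is strictly ergodic.}

Suspending along a contraction of $h$, one gets a smooth Hamiltonian on $Y$, quasi-periodic in time with frequencies $(1,\alpha)$, whose flow on $(\R/\Z)^2\times Y$ is strictly ergodic.

The new case is that of \emph{Diophantine} $\alpha$, meaning that ${\rm dist}(n\alpha,\Z)\ge cn^{-\tau}$ for some $c,\tau>0$ and all $n\ge1$. Almost every number is Diophantine. The remaining irrationals are the Liouville numbers, and for them the classical argument suffices (see \S5).

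The constructions of [AK], [FH], [N], [P] and [HP] rest on fast periodic approximation, and so need Liouville frequencies; see the survey [FK]. In some problems this restriction is a real one. Every Liouville number is the boundary rotation number of a smooth weakly mixing area-preserving diffeomorphism of the disc [FS]. A Diophantine boundary rotation number, on the other hand, forces a set of invariant circles of positive measure [FKr]. Theorem 1.2.A says that Hamiltonian skew products obey no such dichotomy.

The closest earlier result is Eliasson's theorem [E] on $SO(3)$-valued systems with Diophantine frequencies, which is relevant to $Y=S^2$. It is proved by KAM methods in a compact Lie group. To our knowledge, the Diophantine case of 1.2.A is new already for the 2-torus and for surfaces of higher genus.

\subs{1.3 Arbitrary homotopy classes}

Let $(Y,\mu)$ have dimension $d$. A loop of volume-preserving diffeomorphisms generated by vector fields $X_t$ has a \emph{flux} $\int_0^1[i_{X_t}\mu]\,dt\in H^{d-1}(Y,\R)$. Up to sign, this is the Poincar\'e dual of the class of an orbit of the loop.

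\stat{Theorem 1.3.A.}{Let $d\ge4$ and let $\alpha$ be Diophantine. Every loop of volume-preserving diffeomorphisms of $Y$ with zero flux is homotopic, through volume-preserving loops, to a smooth loop $h$ such that $T_{h,\alpha}$ is strictly ergodic.}

If $H_1(Y,\R)=0$, every loop has zero flux, so \emph{all} homotopy classes are represented. On any symplectic manifold, Hamiltonian loops have zero flux. Hence in dimension at least four every Hamiltonian loop can be deformed to a strictly ergodic one once we only ask that volume be preserved. This applies in particular to the loops on the blow-up of $\CP^2$ which are excluded in [P], and it confirms Polterovich's suggestion.

Earlier examples of non-contractible strictly ergodic loops, such as those of Furstenberg [F] and of [P, 1.7.C], use an explicit group action on the fibre. Here nothing is assumed about the loop beyond its flux.

\subs{1.4 Amplifying small perturbations}

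As in the classical method, consider a loop of the form $h(t)=B(t+\alpha)B(t)^{-1}$. Suppose that $B$ has a constant value $K$ on some arc. If on this arc we replace $h$ by $h\,e^X$, where $e^X$ is the time-one map of a vector field $X$, the conjugacy $B$ picks up the factor
$$K^{-1}e^XK.$$
The size of the perturbation is that of $X$, whatever $K$ may be. But if $K$ has large derivatives, this factor can be macroscopic even for tiny $X$. A short product of such factors can then serve as the element $K$ of the next stage, with still larger derivatives. We arrange that the amplification grows faster than any power of the time spent. The polynomial losses caused by a Diophantine rotation then do no harm.

In the Hamiltonian case conjugation preserves the uniform norm of a Hamiltonian function, so only its gradient can be amplified. This is enough to move every point anywhere (\S3). In the volume-preserving case a fixed vector field can be conjugate to arbitrarily small ones (\S4). That allows us to push the topology of a loop into shorter and shorter arcs.

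Producing large diffeomorphisms as conjugates of small ones is the mechanism behind the distortion results of Calegari--Freedman [CF] and Avila [A]. For linear cocycles, large products are used to magnify smooth perturbations in the work of Young [Yo] and Wang--You [WY]. The general strategy of approximating by conjugates of a rotation, and of averaging over finitely many diffeomorphisms, comes from [AK], [FH] and [P].

\subs{1.5 Remarks and open problems}

\noindent{\bf 1.5.A. The Hamiltonian classification.} We do not settle whether a class in $\pi_1(\Ham)$ with zero asymptotic Hofer norm must contain a smooth strictly ergodic Hamiltonian loop. The proof of 1.3.A cannot be transferred, because a non-zero Hamiltonian field is never conjugate to arbitrarily small ones.

\medskip\noindent{\bf 1.5.B. Flux and dimension three.} Our argument leaves open whether 1.3.A holds for loops with non-zero flux, and whether it holds for $d=3$.

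\medskip\noindent{\bf 1.5.C. Size of the loops.} The first stages of the construction are large perturbations. Nothing is claimed about loops which are $C^\infty$-close to a constant, or about analytic loops.

\sect{2. Constructing skew products from amplification schemes}

In this section $G$ is either $\Ham(Y)$ or the identity component of the group of volume-preserving diffeomorphisms. Its Lie algebra $\g$ is a closed subspace of the space of smooth vector fields. We write $K^*X$ for the generator of the flow $K^{-1}e^{sX}K$, and $\|\cdot\|$ for the uniform norm. Constants in $O(\cdot)$ do not depend on the stage $k$.

\subs{2.1 Schemes}

Let $\alpha$ be Diophantine. There is an integer $D\ge2$ such that for all large integers $N$:

\smallskip
(D1) every sequence $t,t+\alpha,\dots,t+(N-1)\alpha$ has discrepancy at most $N^{-1/D}$;

(D2) ${\rm dist}(n\alpha,\Z)>N^{-D}$ for $0<n\le N$.
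\smallskip

\noindent For (D1), and for Koksma's inequality used below, see [KN, Chapter 2]. Put
$$\rho=D(2D+20),\qquad \kappa=2\rho D,\qquad Q_k=Q_0^{\kappa^k},$$
where $Q_0$ is an integer which is large in terms of $\alpha$.

Suppose that for each $k\ge0$ we are given a finite set $\cL_k\subset G$ containing the identity, and a set $\cX_k\subset\g$. A \emph{$k$-move} is a diffeomorphism
$$K^{-1}e^{sX}K,\qquad K\in\cL_k,\quad X\in\cX_k,\quad |s|\le1.$$
The inverse of a $k$-move is a $k$-move. We call these data a \emph{scheme} if the following hold.

\medskip
\noindent(S1) $|\cL_0|\le Q_0/2$ and $|\cL_{k+1}|\le Q_k$. Each element of $\cL_{k+1}$ is a product of at most $Q_k$ $k$-moves.

\smallskip
\noindent(S2) For all $r$ and $n$ we have $\sup_{X\in\cX_k}\|X\|_{C^r}=O(Q_k^{-n})$.

\smallskip
\noindent(S3) For each $k$ there is a random product $g$ of at most $Q_k$ $k$-moves such that, for every $p\in Y$, the law of $g(p)$ is at least $\mu/Q_k$.
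\medskip

Consider a loop of the form
$$\Gamma(s)=e^{sV_1}\cdots e^{sV_m},\qquad 0\le s\le1,\qquad \Gamma(1)=\id .$$
The scheme \emph{carries} $\Gamma$ if $m\le Q_0$ and if, for every $k$, each $V_i$ equals $K^*X$ for some $K\in\cL_k$ and $X\in\cX_k$. Every scheme carries the constant loop, with $m=0$.

\stat{Theorem 2.1.A.}{If a scheme carries $\Gamma$, there is a smooth loop $h$ in $G$, homotopic to $\Gamma$, such that $T_{h,\alpha}$ is strictly ergodic.}

The proof occupies the rest of this section.

\subs{2.2 Averaging with few moves}

First we note that
\begin{equation}\label{lip}
\hbox{every $k$-move has Lipschitz constant } e^{O(Q_k)} .
\end{equation}
Indeed, let $\ell_k$ be the supremum of the logarithms of these constants. By (S1) and (S2), $\ell_{k+1}\le2Q_k\ell_k+C$ with $C$ independent of $k$. Since $Q_{k+1}\ge3Q_k^2$, induction gives $\ell_k=O(Q_k)$.

\stat{Lemma 2.2.A.}{For each $k$ let $\Psi_{k,0},\dots,\Psi_{k,k}$ be functions on $Y$ with zero mean, bounded by $1$, with Lipschitz constants $e^{O(Q_k)}$. Put $M=Q_k^6$. Then the infimum of
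\begin{equation}\label{avg}
\max_{j\le k}\Big\|\frac1M\sum_{i=1}^M\Psi_{k,j}\circ g_i\Big\|
\end{equation}
over all $g_1,\dots,g_M$, each a product of at most $Q_k^3$ $k$-moves, tends to $0$ as $k\to\infty$.}

\noindent{\it Proof:} Write $Q=Q_k$ and take $g$ from (S3). The operator $f\mapsto{\bf E}(f\circ g)$ preserves the mean, and it multiplies the oscillation by at most $1-1/Q$. So if $\hat g$ is a product of $Q^2$ independent copies of $g$, then $\|{\bf E}(\Psi_{k,j}\circ\hat g)\|\le2e^{-Q}$.

Let $g_1,\dots,g_M$ be independent copies of $\hat g$. For a given point and a given $j$, Hoeffding's inequality shows that the average in (\ref{avg}) differs from its expectation by more than $Q^{-1/2}$ with probability at most $2\exp(-Q^5/2)$. By (\ref{lip}) this average has Lipschitz constant $\exp O(Q^4)$. It is therefore determined, up to $Q^{-1/2}$, by its values on a fixed net of $\exp O(Q^4)$ points. For large $k$, a union bound over the net and over $j$ gives a sample for which (\ref{avg}) is at most $3Q^{-1/2}$. \QED

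\subs{2.3 The inductive step}

Put $\lambda_k=Q_k^{-\rho}$. Let $\Delta_k$ be the arc $[-\lambda_k,0]$ for even $k$, and $[0,\lambda_k]$ for odd $k$. Fix a smooth function $\beta:[0,1]\to[0,1]$ equal to $1$ near $0$ and to $0$ near $1$. Define smooth loops $\Gamma_k$ by
$$\Gamma_k(t)=\Gamma\big(\beta(|t|/\lambda_k)\big)^{(-1)^k}\ \hbox{ on }\Delta_k,\qquad \Gamma_k(t)=\id\ \hbox{ elsewhere}.$$
The loop $\Gamma_0$ is homotopic to $\Gamma$.

Let $I_k$ be the arc $\Delta_k\cup\Delta_{k+1}$ with its right endpoint removed. Let $v_k$ be the function on $I_k$ equal to $\beta(|t|/\lambda_j)$ on $\Delta_j$ for $j=k,k+1$. It is smooth, it vanishes near the ends of $I_k$, and
\begin{equation}\label{defect}
\Gamma_k(t)\Gamma_{k+1}(t)^{-1}=\Gamma(v_k(t))^{(-1)^k}\qquad(t\in I_k).
\end{equation}

We shall construct smooth loops $B_k$ in $G$ with the following property:

\medskip
\noindent(U$_k$) for each $K\in\cL_k$ there is an arc $U_K$ of length at least $1/Q_k$ on which $B_k\equiv K$.
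\medskip

\noindent Our approximations to $h$ will be
$$h_k(t)=B_k(t+\alpha)\,\Gamma_k(t)\,B_k(t)^{-1}.$$
A loop $B_0$ with (U$_0$) exists because $|\cL_0|\le Q_0/2$. The loop $h_0$ is homotopic to $\Gamma$.

Fix functions $\psi_0,\psi_1,\dots$ on $S^1\times Y$, with zero mean and $C^1$-norm at most $1$, whose span is dense among continuous functions with zero mean. Suppose that $B_k$ is given, and write $Q=Q_k$, $I=I_k$, $M=Q^6$. Put
$$\Psi_{k,j}(p)=\int_{S^1}\psi_j(t,B_k(t)p)\,dt .$$
Choose $g_1,\dots,g_M$, each a product of at most $Q^3$ $k$-moves, for which the quantity (\ref{avg}) is within $1/Q$ of its infimum. Denote this quantity by $\varepsilon_k$.

We look for smooth maps $S_k:S^1\to G$ and $X_k:S^1\to\g$ such that
\begin{equation}\label{base}
S_k(t)=\id,\quad X_k(t)=0,\quad S_k(t+\alpha)=\Gamma_k(t)\Gamma_{k+1}(t)^{-1}\qquad(t\in I),
\end{equation}
\begin{equation}\label{step}
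S_k(t+\alpha)=B_k(t)^{-1}e^{X_k(t)}B_k(t)\,S_k(t)\qquad(t\notin I).
\end{equation}
Then we set $B_{k+1}=B_kS_k$. Both $\Gamma_k$ and $\Gamma_{k+1}$ are trivial outside $I$, so (\ref{base}) and (\ref{step}) give
\begin{equation}\label{pert}
h_{k+1}(t)=h_k(t)\,e^{X_k(t)} .
\end{equation}

\medskip\noindent{\bf Columns.} The first return time of the rotation to $I$ has at most two discontinuities. Indeed, for each endpoint of $I$, at most one interior point of $I$ reaches that endpoint no later than its first return. Thus $I$ splits into at most three arcs $J$ with constant return times $N_J$. The arcs $J+n\alpha$, $0\le n<N_J$, are the \emph{floors} of the \emph{column} over $J$. The floors of all columns partition the circle. Since $\lambda_k<|I|<2\lambda_k$, properties (D2) and (D1) give
$$Q^{2D+19}\le N_J\le Q^{\rho D}.$$
By (D1) again, for each $K\in\cL_k$, among any $Q^{2D}$ consecutive integers $n$ there is one with $I+n\alpha\subset U_K$.

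We define $X_k$ floor by floor, and $S_k$ is then determined by (\ref{base}) and (\ref{step}). The only consistency condition is that $S_k$ be the identity again when the column returns to $I$.

Let $s$ be a function on the base with $|s|\le1$. To \emph{perform} the move $K^{-1}e^{sX}K$, we go up to the next floor with $I+n\alpha\subset U_K$, and there we put $X_k(t+n\alpha)=s(t)X$. On all floors where nothing is performed, $X_k=0$. By (\ref{step}), performing a move multiplies $S_k$ on the left by that move. It uses up at most $Q^{2D}$ floors.

\medskip\noindent{\bf The program.} It has three parts.

\smallskip
(i) On floor $1$ the value of $S_k$ is given by (\ref{defect}). Since the scheme carries $\Gamma$, we can undo it by performing $m$ moves with parameters $s=\pm v_k$. We do this on the same floors in all columns. After that, $S_k=\id$.

\smallskip
Nothing more is done in columns with $|J|<Q^{-\kappa}$. Their total measure is at most $1/Q$. In each other column choose a subarc $J'\subset J$ of length $(1-1/Q)|J|$. Choose also a smooth function $\chi_J$ with values in $[0,1]$, equal to $1$ on $J'$, vanishing near the ends of $J$, and with $\|\chi_J\|_{C^r}=O(Q^{(\kappa+1)r})$.

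Let $w$ be a product of $k$-moves. An \emph{excursion to $w$} consists of three stages. We perform the moves of $w$ with their parameters multiplied by $\chi_J$. Then we pause. Then we perform the inverses of these modified moves in the opposite order. During the pause, $S_k\equiv w$ on the floors over $J'$. After the excursion, $S_k=\id$ over the whole of $J$.

\smallskip
(ii) Make an excursion to each $K'\in\cL_{k+1}$, using the product provided by (S1). In each of them, pause until a floor inside $U_{\id}$ has been reached.

\smallskip
(iii) Parts (i) and (ii) fit into the first $\lfloor N_J/Q\rfloor$ floors. Above these, mark $M$ consecutive blocks of $\lfloor(1-1/Q)N_J/M\rfloor\ge Q^{2D+12}$ floors each. In the $i$-th block make an excursion to $g_i$. The moves need at most $Q^{2D+3}$ floors at each end of the block, and we pause on all the others.

\medskip
This defines $S_k$ and $X_k$. They are smooth, because $v_k$ and $\chi_J$ vanish near the ends of their arcs.

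The longest base $J$ has $|J'|\ge\lambda_k/4\ge1/Q_{k+1}$. For each $K'\in\cL_{k+1}$, part (ii) provides a floor over this $J'$ on which $B_k\equiv\id$ and $S_k\equiv K'$. So (U$_{k+1}$) holds, and the induction continues.

Fewer than $Q^{10}$ moves are performed in each column. We record four consequences of the construction.

\medskip
\noindent(a) For all $r,n$, the field $X_k$ has norm $O(Q_k^{-n})$ in $C^r(S^1\times Y)$. This follows from (S2), since each derivative of $v_k$ and $\chi_J$ is bounded by a power of $Q_k$.

\smallskip
\noindent(b) Let $E_k$ be the union of $I_k$ and the floors on which moves are performed. Then $|E_k|\le2Q_k^{10-\rho}$. For $t\notin E_k$ we have $S_k(t+\alpha)=S_k(t)$ and
$$h_{k+1}(t)=h_k(t)=B_k(t+\alpha)B_k(t)^{-1}.$$

\noindent(c) The pauses of part (iii) give at most $Q_{k+1}$ disjoint arcs, on each of which $S_k$ is constant. Those belonging to the $i$-th blocks have total length $(1+O(1/Q_k))/M$, and on them $S_k\equiv g_i$.

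\smallskip
\noindent(d) $\varepsilon_k\to0$. Indeed, by (\ref{lip}) each $S_j(t)$ has Lipschitz constant $\exp O(Q_j^{11})$. Hence $B_k(t)=B_0(t)S_0(t)\cdots S_{k-1}(t)$ has Lipschitz constant $e^{O(Q_k)}$. The functions $\Psi_{k,j}$ have zero mean because $B_k(t)$ preserves $\mu$. So Lemma 2.2.A applies.

\subs{2.4 Passing to the limit}

\stat{Lemma 2.4.A.}{Let $u_k^s(t)\in G$ depend smoothly on $(s,t)\in[0,1]\times S^1$, with $u_k^0=\id$. Regard $u_k$ as a self-map of $[0,1]\times S^1\times Y$. Suppose that for every $r$ the $C^r$-distances from $u_k$ to the identity are summable. Then $u_0u_1\cdots u_k$ converges in $C^\infty$ to a smooth family in $G$ which is the identity for $s=0$.}

\noindent{\it Proof:} Composing on the right with a map which is $\delta$-close to the identity in $C^r$ multiplies the $C^r$-norm by at most $1+O(\delta)$. So the partial products are bounded in every $C^r$. Two consecutive partial products then differ in $C^r$ by at most a constant times the $C^r$-distance from $u_k$ to the identity. Hence they converge.

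For each $(s,t)$ the limit preserves $\mu$ and is homotopic to the identity, so it is a diffeomorphism. The vector field generating the limit in the variable $s$ lies in $\g$, because $\g$ is closed. \QED

Apply the lemma to $u_k^s(t)=e^{sX_k(t)}$, which is allowed by (a). By (\ref{pert}), the loops $h_k$ converge to a smooth loop $h$ in $G$. This loop is homotopic to $h_0$, and hence to $\Gamma$.

\subs{2.5 Unique ergodicity}

Fix $j$, and write $\psi=\psi_j$ and $\Psi_k=\Psi_{k,j}$. Put $L_k=Q_k^{2D}$ and
$$A_k(t,p)=\frac1{L_k}\sum_{n=0}^{L_k-1}\psi\big(t+n\alpha,\,B_k(t+n\alpha)p\big).$$

\stat{Lemma 2.5.A.}{$\sup_{t,p}|A_k(t,p)-\Psi_k(p)|\to0$ as $k\to\infty$.}

\noindent{\it Proof:} Fix $i$ and let $k>i$. By (c), the product $S_i\cdots S_{k-1}$ is constant on each of $O(Q_k)$ disjoint arcs whose union $Z$ has length $1-O(1/Q_i)$. Since $B_k=B_iS_i\cdots S_{k-1}$, on each of these arcs the function $f(t)=\psi(t,B_k(t)p)$ has a Lipschitz constant $C_i$ which does not depend on $k$ or $p$.

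Therefore ${\bf 1}_Zf$ and ${\bf 1}_Z$ have variation at most $C_i+O(Q_k)$. By (D1) and Koksma's inequality, their averages over $L_k$ consecutive points of an orbit differ from their integrals by at most $(C_i+O(Q_k))Q_k^{-2}$. As $|f|\le1$, the upper limit of the supremum in the lemma is $O(1/Q_i)$. Now let $i\to\infty$. \QED

Let $F_k$ be the set of $t$ such that $t+n\alpha\in\bigcup_{l\ge k}E_l$ for some $0\le n<L_k$. By (b), $|F_k|=O(Q_k^{2D+10-\rho})\to0$. For $t\notin F_k$ and $0\le n<L_k$, we have $S_k(t+n\alpha)=S_k(t)$ and
\begin{equation}\label{orbit}
T_{h,\alpha}^n(t,p)=\big(t+n\alpha,\,B_k(t+n\alpha)B_k(t)^{-1}p\big).
\end{equation}

We claim that $\|\Psi_k\|\to0$. The following equalities hold uniformly in $p$:
\begin{align*}
\Psi_{k+1}(p)&=\int\frac1{L_k}\sum_{n=0}^{L_k-1}\psi\big(t+n\alpha,\,B_k(t+n\alpha)S_k(t+n\alpha)p\big)\,dt\\
&=\int A_k(t,S_k(t)p)\,dt+o(1)\\
&=\int\Psi_k(S_k(t)p)\,dt+o(1)\\
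&=\frac1M\sum_{i=1}^M\Psi_k(g_ip)+o(1).
\end{align*}
They use, in turn, the rotation invariance of $dt$, the smallness of $F_k$, Lemma 2.5.A, and (c). For $k\ge j$ the last average is bounded by $\varepsilon_k$, so the claim follows from (d).

Finally, let $\nu$ be a $T_{h,\alpha}$-invariant probability measure. Its projection to $S^1$ is Lebesgue measure. By invariance and (\ref{orbit}),
$$\int\psi\,d\nu=\int A_k\big(t,B_k(t)^{-1}p\big)\,d\nu(t,p)+O(|F_k|).$$
The right hand side is at most $\|\Psi_k\|+o(1)$ in absolute value. Thus $\int\psi_j\,d\nu=0$ for every $j$, and $\nu=dt\times\mu$. This proves Theorem 2.1.A. \QED

\sect{3. A Hamiltonian scheme}

\stat{Proposition 3.0.A.}{For $G=\Ham(Y)$ there is a scheme for every sufficiently large $Q_0$.}

Together with Theorem 2.1.A, applied to the constant loop, this proves Theorem 1.2.A for Diophantine $\alpha$.

\subs{3.1 Shears in thin cells}

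Let $\dim Y=2n$. Multiplying the symplectic form by a constant does not change $G$. So we may fix finitely many Darboux charts $(x,y)\in(-3,3)^n\times(-3,3)^n$ whose \emph{small cubes} $(-\frac12,\frac12)^{2n}$ cover $Y$. With each of these charts we also include the rotated chart $(y,-x)$. Below, $|\cdot|$ is the maximum norm on $\R^n$, and Hamilton's equations are $\dot x=\partial_yH$, $\dot y=-\partial_xH$.

Work in one chart. A \emph{cell} of width $\delta$ is a subset of $[-1,1]^{2n}$ of the form
$$\{|x-x_0|\le\delta,\ |y|\le1\}.$$
On it we use the coordinates $(\xi,y)\in[-1,1]^{2n}$, where $\xi=(x-x_0)/\delta$. Its \emph{core} is the set $|\xi|\le\frac12$. We say that $K\in G$ \emph{reads} the cell if $K$ maps it into $[-1,1]^{2n}$ and
$$y\circ K=\xi\quad\hbox{on the cell}.$$
One diffeomorphism may read many cells. Nothing is required of it elsewhere.

Fix a function $\eta$, compactly supported in the chart and equal to $1$ on $[-2,2]^{2n}$. Given smooth functions $f_1,\dots,f_n$ on $\R$, write $f(y)=(f_1(y_1),\dots,f_n(y_n))$. Let $X_f$ be the field with Hamiltonian
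\begin{equation}\label{ham}
\delta\,\eta(x,y)\sum_{i=1}^n\int_0^{y_i}f_i(u)\,du .
\end{equation}
Put $\sH_f=e^{X_f}$ and $\sV_f=K^{-1}e^{-X_f}K$. On every cell of width $\delta$ read by $K$,
\begin{equation}\label{shear}
\sH_f(\xi,y)=(\xi+f(y),\,y),\qquad \sV_f(\xi,y)=(\xi,\,y+f(\xi)).
\end{equation}
Each formula is valid at all points of the cell for which its right hand side again lies in the cell. For $\sH_f$ this is clear. The Hamiltonian of $\sV_f$ is minus the composition of (\ref{ham}) with $K$. On the cell it equals $-\delta\sum_i\int_0^{\xi_i}f_i$, whose trajectories are the straight segments in question.

Thus a field of size about $\delta$ produces displacements of order one.

\subs{3.2 Reading thinner cells}

Let $0<\theta\le\frac15$. Fix a smooth $5$-periodic function $\phi$ with $\phi(u)=u$ for $|u|\le2$. For $o\in\{0,\dots,4\}^n$ let $\phi_o$ have the components $\phi(u/\theta-o_i)$. Call $c\in\R^n$ an \emph{$o$-centre} if $c\in\theta(o+5\Z^n)$ and $|c|\le1-2\theta$. Then
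$$\phi_o(u)=(u-c)/\theta\qquad\hbox{for }|u-c|\le2\theta .$$
Let $l(u)=-\theta u$, and define
$$\sR_o=\sH_l\,\sV_{\phi_o}\,\sH_l,\qquad \sR'_o=\sV_l\,\sH_{\phi_o}\,\sV_l .$$

Take a point of a cell read by $K$, and suppose that $|\xi-c|\le\theta$ for an $o$-centre $c$. The three factors of $\sR_o$ send it successively to
$$(\xi-\theta y,\ y),\qquad\Big(\xi-\theta y,\ \frac{\xi-c}\theta\Big),\qquad\Big(c-\theta y,\ \frac{\xi-c}\theta\Big).$$
All three points lie in the cell, so (\ref{shear}) applies at each step. Exchanging the roles of the variables, we get
$$\sR'_o(\xi,y)=\Big(\frac{y-c}\theta,\ c-\theta\xi\Big)\qquad\hbox{if }|y-c|\le\theta .$$

\stat{Lemma 3.2.A.}{Let $m$ be odd. Consider the $5^{nm}$ diffeomorphisms
$$K'=\sR_{o_m}\sR'_{o_{m-1}}\cdots\sR_{o_3}\sR'_{o_2}\sR_{o_1}.$$
Every point in the core of a cell of width $\delta$ read by $K$ lies in the core of a cell of width $\delta\theta^m$ read by one of them.}

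\noindent{\it Proof:} If $|a|\le\frac12$, then $a=c+\theta a'$, where $c$ is a nearest point of $\theta\Z^n$ and $|a'|\le\frac12$. Since $|c|\le\frac12+\frac\theta2\le1-2\theta$, the point $c$ is an $o$-centre for some $o$. Repeating this $m$ times, we write the $\xi$-coordinate of the given point as
$$\xi=c_1+\theta c_2+\dots+\theta^{m-1}c_m+\theta^ma,\qquad |a|\le\tfrac12,$$
where $c_j$ is an $o_j$-centre.

Now let $a$ and $y$ range over $[-1,1]^n$. This describes a cell of width $\delta\theta^m$ whose core contains the given point. Every tail $c_j+\theta c_{j+1}+\dots+\theta^{m-j+1}a$ lies in $[-1,1]^n$. By the formulas above, each factor of $K'$ removes the leading term of the current tail, divides by $\theta$, and writes the result into the other coordinate. The point stays in the original cell throughout. Since $m$ is odd, at the end the $y$-coordinate is $a$. So $K'$ reads the new cell. \QED

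\subs{3.3 Proof of 3.0.A}

Put $\theta_k=1/Q_k$, $\delta_0=1$ and $\delta_{k+1}=\delta_k\theta_k^{2k+1}$. For each chart we construct a family $\cK_k$ of $5^{nk^2}$ elements of $G$ with the following property. Every point with $|x|\le\frac12$, $|y|\le1$ lies in the core of a cell of width $\delta_k$ read by an element of $\cK_k$.

The family $\cK_0$ consists of one element, equal to the quarter turn $(x,y)\mapsto(-y,x)$ on $[-1,1]^{2n}$. It is obtained by cutting off a quadratic Hamiltonian. The family $\cK_{k+1}$ is obtained by applying Lemma 3.2.A to each element of $\cK_k$, with $\delta=\delta_k$, $\theta=\theta_k$ and $m=2k+1$.

Let $\cL_k$ consist of the identity and the families $\cK_k$ of all charts. Let $\cX_k$ consist of the fields $X_f$ of all charts, with $\delta=\delta_k$ and $\theta=\theta_k$, where $f$ is $l$, or one of the $\phi_o$, or a constant in $[-2,2]^n$. The corresponding maps $\sH_f$ and $\sV_f$ are $k$-moves.

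\medskip
(S1) Elements of $\cL_{k+1}$ are products of at most $3(2k+1)$ $k$-moves, and there are $O(5^{n(k+1)^2})$ of them. Both numbers are less than $Q_0^{\kappa^k}$ for all $k$, once $Q_0$ is large.

\medskip
(S2) For $X\in\cX_k$ we have $\|X\|_{C^r}=O(\delta_kQ_k^{r+1})$. For $k\ge1$,
$$\delta_k\le Q_{k-1}^{-(2k-1)}=Q_k^{-(2k-1)/\kappa}.$$
The exponent tends to $-\infty$, and (S2) follows.

\medskip
(S3) In a given chart choose $K\in\cK_k$ and a constant $f\in[-2,2]^n$, uniformly and independently, and apply $\sV_f$. Let $p=(x,y)$ lie in the small cube. With probability at least $5^{-nk^2}$, the element $K$ reads a cell containing $p$. By (\ref{shear}), the law of the image of $p$ is then at least a constant times Lebesgue measure on $\{x\}\times(-\frac12,\frac12)^n$.

Follow this by an independent move of the same kind in the rotated chart, and call the pair a \emph{step}. Starting from any point of the small cube, the law after one step is at least $c\,5^{-2nk^2}\mu$ on that cube. Here $c>0$ does not depend on $k$ or $Q_0$.

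As $Y$ is connected, there is an $N$ such that any two small cubes are joined by a chain of exactly $N$ small cubes in which consecutive ones overlap; repetitions are allowed. Make $N$ independent steps, each in a chart chosen uniformly at random. From any starting point, the resulting law is at least $c'\,5^{-2nNk^2}\mu$ on all of $Y$. For large $Q_0$ this exceeds $\mu/Q_k$ for every $k$. \QED

\sect{4. A volume-preserving scheme}

Now let $G$ be the identity component of the group of volume-preserving diffeomorphisms, with $d=\dim Y\ge4$. Theorem 1.3.A follows from Theorem 2.1.A and the next statement.

\stat{Proposition 4.0.A.}{Every class in $\pi_1(G)$ with zero flux contains a loop which, for every sufficiently large $Q_0$, is carried by a scheme.}

\subs{4.1 Horocycle flows in a ball}

The Brieskorn sphere $\Sigma=\Sigma(2,3,13)$ is a quotient of the universal cover of $SL_2(\R)$ by a cocompact lattice [M]. It bounds a Mazur manifold [AKi], whose double is $S^4$, and so it embeds in $\R^4$. Hence $\Sigma\times\R^{d-3}$ embeds in a ball of $Y$.

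Write $z$ for the coordinate in $\R^{d-3}$. After reparametrizing one component of $z$ and rescaling, we may assume that on $\{|z|<3\}$ the form $\mu$ is a constant multiple of the product of Haar measure and $dz$.

Let $W_\pm$ be the fields on $\Sigma$ generating the upper and lower unipotent subgroups. For any smooth $f(z)$ supported in $\{|z|<3\}$, the fields $fW_\pm$ extend by zero to divergence-free fields on $Y$. They have zero flux, because they are supported in a ball.

The unipotent subgroups generate $SL_2(\R)$. So the matrix ${\rm diag}(2^{-1/2},2^{1/2})$ has a lift whose action $a$ on $\Sigma$ is a product of a fixed number $\ell$ of maps $e^{sW_\pm}$ with $|s|\le1$. It satisfies
\begin{equation}\label{sl}
(a^{\pm1})^*W_\pm=2W_\pm .
\end{equation}

Fix a smooth function $\chi(z)$, not identically zero, supported in $\{|z|<1\}$. Put $V=\chi W_+$.

\stat{Lemma 4.1.A.}{Every class in $\pi_1(G)$ with zero flux contains a loop $\Gamma(s)=e^{sV_1}\cdots e^{sV_m}$, where $V_i=\pm b_i^*V$ and $b_i\in G$.}

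\noindent{\it Proof:} Let $\widetilde G_0$ be the kernel of the flux homomorphism on the universal cover of $G$, and let $G_0$ be its image in $G$. By a theorem of Thurston, $\widetilde G_0$ is perfect and $G_0$ is simple [B, Chapter 5].

Let $N$ be the normal subgroup of $\widetilde G_0$ generated by the class of the path $e^{sV}$, $0\le s\le1$. Since $e^V\ne\id$, simplicity shows that $N$ maps onto $G_0$. The kernel of $\widetilde G_0\to G_0$ is central, so $\widetilde G_0/N$ is abelian. Since $\widetilde G_0$ is perfect, $N=\widetilde G_0$. Thus the given class is a product of conjugates of this path and of its inverse. \QED

\subs{4.2 Proof of 4.0.A}

Take $\Gamma$ from Lemma 4.1.A. The group $G$ acts transitively on non-zero tangent vectors. So we can extend the list $b_1,\dots,b_m$ to a finite list $b_1,\dots,b_{m'}$ for which the fields $b_i^*V$ span the tangent space at every point.

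Choose smooth functions $\chi_k(z)$, supported in $\{|z|<2\}$ and equal to $1$ on $\{|z|\le1\}$, such that
$$\chi_k\equiv1\hbox{ on the support of }\chi_{k+1},\qquad \|\chi_k\|_{C^r}=O(2^{kr}).$$
Put $n_0=0$ and $n_{k+1}=\lfloor\sqrt{Q_k}\rfloor$. We define $K_k^\pm\in G$, preserving each slice $\Sigma\times\{z\}$ and acting on it as $a^{\pm n_k}$ whenever $z$ lies in the support of $\chi_k$.

Take $K_0^\pm=\id$. To get $K_{k+1}^\pm$, write $a^{\pm n_{k+1}}$ as a product of $\ell n_{k+1}$ maps $e^{sW_\pm}$ and replace each $W_\pm$ by $\chi_kW_\pm$. The result has the required property, since $\chi_k\equiv1$ on the support of $\chi_{k+1}$. By (\ref{sl}),
\begin{equation}\label{amp}
(K_k^\pm)^*\big(2^{-n_k}\chi_kW_\pm\big)=\chi_kW_\pm,\qquad (K_k^+)^*\big(2^{-n_k}V\big)=V .
\end{equation}

Let $\cL_k$ consist of the identity and the elements $b_i^{-1}K_k^\pm b_i$, for $i\le m'$. Let $\cX_k$ consist of the fields $2^{-n_k}b_i^*(\chi_kW_\pm)$ and $2^{-n_k}b_i^*V$, together with their negatives. By (\ref{amp}), for $|s|\le1$ the time-$s$ maps of $b_i^*(\chi_kW_\pm)$ and of $b_i^*V$ are $k$-moves.

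Property (S1) holds for large $Q_0$, because $|\cL_k|\le2m'+1$ and $\ell n_{k+1}\le Q_k$. Property (S2) holds because $n_k=\lfloor Q_k^{1/(2\kappa)}\rfloor$ for $k\ge1$, so that $2^{-n_k}$ decays faster than any power of $Q_k$.

For (S3), consider the product of the time-$s_i$ maps of the fields $b_i^*V$, with $(s_i)$ uniform in $[-1,1]^{m'}$. For each $p$, the map from $(s_i)$ to the image of $p$ is a submersion at the origin. By compactness, the law of this image is at least $c\mu$ on a ball of fixed radius about $p$, with $c>0$ independent of $p$. Since $Y$ is connected, a product of a fixed number of independent copies gives a law which is at least $c'\mu$ on all of $Y$. This random product does not depend on $k$, so (S3) holds for large $Q_0$.

Finally, by the second identity in (\ref{amp}), the scheme carries $\Gamma$. \QED

\sect{5. APPENDIX: Liouville rotation numbers}

To finish the proof of Theorem 1.2.A we treat Liouville $\alpha$. The argument is the classical one of [FH] and [P], carried out with $\alpha$ fixed. We use Polterovich's averaging property [P, 2.1.B and step 1 of 5.1]:

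\medskip\noindent{\sl For every continuous function $\Psi$ on $Y$ with zero mean and every $\varepsilon>0$, there is a smooth loop $g$ in $\Ham(Y)$ with $|\int_0^1\Psi(g(s)p)\,ds|<\varepsilon$ for all $p$.}\medskip

Start with $B_0\equiv\id$. Suppose that $h_k(t)=B_k(t+\alpha)B_k(t)^{-1}$ is given, together with one of the functions $\psi=\psi_j$ of 2.3. Apply the averaging property to $\Psi(p)=\int\psi(t,B_k(t)p)\,dt$, with $\varepsilon=2^{-k}$. For an integer $q$ put $B_{k+1}(t)=B_k(t)g(qt)$. As $q\to\infty$,
$$\int\psi(t,B_{k+1}(t)p)\,dt\longrightarrow\int\Psi(g(s)p)\,ds$$
uniformly in $p$. So for large $q$ the left hand side is less than $2^{-k}$ in absolute value.

Let $\sigma$ be the difference between $q\alpha$ and the nearest integer. Then $h_{k+1}=h_ku_k^1$, where
$$u_k^s(t)=B_k(t)\,g(qt+s\sigma)\,g(qt)^{-1}B_k(t)^{-1}.$$
The $C^k$-distance from $u_k$ to the identity is at most $Cq^k|\sigma|$, with $C$ independent of $q$. Since $\alpha$ is Liouville, this can be made as small as we wish, with $q$ arbitrarily large.

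The map $T_{h_{k+1},\alpha}$ is conjugate by $B_{k+1}$ to the product of the rotation and the identity. So the Birkhoff averages of $\psi$ converge uniformly to values of the integral above. Hence, for some $N_k$, the average of length $N_k$ has uniform norm less than $2^{-k}$. This inequality survives $C^0$-small changes of the loop.

Choose the successive $u_k$ so small that Lemma 2.4.A applies and that all the earlier inequalities hold for the limit $h$. Let each $\psi_j$ be used infinitely often. Then $h$ is a smooth contractible Hamiltonian loop, and every $T_{h,\alpha}$-invariant probability measure annihilates every $\psi_j$. Thus $T_{h,\alpha}$ is strictly ergodic. \QED

\sect{References}

\bib{A} A.~Avila, Distortion elements in ${\rm Diff}^\infty(\R/\Z)$, arXiv:0808.2334.

\bib{AK} D.~Anosov and A.~Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, {\it Trans. Moscow Math. Soc.} {\bf 23} (1970), 1--35.

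\bib{AKi} S.~Akbulut and R.~Kirby, Mazur manifolds, {\it Michigan Math. J.} {\bf 26} (1979), 259--284.

\bib{B} A.~Banyaga, {\it The Structure of Classical Diffeomorphism Groups}, Kluwer, 1997.

\bib{CF} D.~Calegari and M.~Freedman, Distortion in transformation groups, {\it Geom. Topol.} {\bf 10} (2006), 267--293.

\bib{E} L.~H.~Eliasson, Ergodic skew-systems on $T^d\times SO(3,\R)$, {\it Ergodic Theory Dynam. Systems} {\bf 22} (2002), 1429--1449.

\bib{F} H.~Furstenberg, Strict ergodicity and transformation of the torus, {\it Amer. J. Math.} {\bf 83} (1961), 573--601.

\bib{FH} A.~Fathi and M.~Herman, Existence de diff\'eomorphismes minimaux, {\it Ast\'erisque} {\bf 49} (1977), 37--59.

\bib{FK} B.~Fayad and A.~Katok, Constructions in elliptic dynamics, {\it Ergodic Theory Dynam. Systems} {\bf 24} (2004), 1477--1520.

\bib{FKr} B.~Fayad and R.~Krikorian, Herman's last geometric theorem, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 42} (2009), 193--219.

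\bib{FS} B.~Fayad and M.~Saprykina, Weak mixing disc and annulus diffeomorphisms with arbitrary Liouville rotation number on the boundary, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 38} (2005), 339--364.

\bib{HP} L.~Hern\'andez-Corbato and F.~Presas, The conjugation method in symplectic dynamics, arXiv:1605.09161.

\bib{KN} L.~Kuipers and H.~Niederreiter, {\it Uniform Distribution of Sequences}, Wiley, 1974.

\bib{M} J.~Milnor, On the 3-dimensional Brieskorn manifolds $M(p,q,r)$, in {\it Knots, Groups, and 3-Manifolds}, Ann. of Math. Studies {\bf 84} (1975), 175--225.

\bib{N} M.~Nerurkar, On the construction of smooth ergodic skew-products, {\it Ergodic Theory Dynam. Systems} {\bf 8} (1988), 311--326.

\bib{P} L.~Polterovich, Hamiltonian loops from the ergodic point of view, {\it J. Eur. Math. Soc.} {\bf 1} (1999), 87--107; arXiv:math/9806152.

\bib{WY} Y.~Wang and J.~You, Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles, {\it Duke Math. J.} {\bf 162} (2013), 2363--2412.

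\bib{Yo} L.-S.~Young, Lyapunov exponents for some quasi-periodic cocycles, {\it Ergodic Theory Dynam. Systems} {\bf 17} (1997), 483--504.

\end{document}
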